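\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Hur}{\operatorname{Hur}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\NN}{\mathbb N_0}
\newcommand{\II}{\mathbb I}
\newcommand{\PP}{\mathbb P}

\title{Cartan Matrices and the Birational Type of Hurwitz Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finite group of nilpotency class at most two and let $X$ be a
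generating union of conjugacy classes. We determine when all Hurwitz spaces
of covers of the affine line with local monodromy in $X$ are unirational.
This happens exactly when a generalized Cartan matrix attached to $X$ has
only blocks of finite or affine type. Otherwise some Hurwitz space carries a
nonzero holomorphic form of positive degree. For an arbitrary finite group,
we give a spectral condition on a family of conjugacy classes under which the
Hurwitz spaces are of general type for all large branching vectors in an open
cone. As an application, we exhibit a group of order $2^{11}$ with ten
classes of involutions whose Hurwitz spaces are all unirational below $1240$
branch points, but are not all unirational.
\end{abstract}

\section{Introduction}

\subsection{Notation}
The following conventions are in force.
\begin{itemize}
\item Varieties are complex, and components are irreducible components. A
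rational differential form is \emph{holomorphic} if it is regular on a smooth
projective model.
\item $G$ is a finite group generated by $X=C_1\cup\dots\cup C_\theta$, where
the $C_i$ are distinct nontrivial conjugacy classes. We put
$\II=\{1,\dots,\theta\}$.
\item For a vector $k$ of nonnegative integers, $|k|$ is the sum of its
entries. Vectors are ordered componentwise. The letter $n$ denotes an element
of $\NN^\theta$, and $N=|n|$.
\item $\Hur_n$ is the Hurwitz space of pointed $G$-covers of $\mathbb A^1$
with $n_i$ branch points of type $C_i$. The corresponding space of covers of
$\PP^1$, modulo $\PGL_2$, is $\mathcal H_n$. Covers need not be connected.
\item $\rho(T)$ is the spectral radius of a matrix $T$, and
$\langle t\rangle\in[0,1)$ is the representative of $t\in\QQ/\ZZ$.
\end{itemize}

\subsection{From simple covers to Galois covers}
It is an old problem to decide which families of branched covers of the line
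can be written down with free parameters. Simply branched covers of degree at
most five form unirational families in every genus; see \cite{AC,Kan}. Geiss
\cite{Gei} proved unirationality for many genera in degree six, and further
cases in higher degree appear in \cite{KT}. In the opposite direction, Farkas
and Mullane \cite{FM} studied the Kodaira dimension of Hurwitz spaces of
simple covers with ordered branch points.

The question makes sense for every finite group. It matters in inverse Galois
theory, where regular realizations of groups are produced from rational
points of Hurwitz spaces \cite{FV}. We consider the following form of it,
which is uniform in the number of branch points.

\medskip
\noindent\textbf{Problem.} For which pairs $(G,X)$ is every component of every
$\Hur_n$ unirational?
\medskip

For abelian groups the Hurwitz spaces are open subsets of affine spaces. We
solve the problem for the next class of groups, those of nilpotency class
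two, and for arbitrary $X$. For general groups we prove only a sufficient
condition for a negative answer.

Dynkin diagrams have already appeared near this question. The homology of
Hurwitz spaces is computed by quantum shuffle algebras \cite{ETW}.
Finite-dimensional Nichols algebras of types $A,D,E$ exist over groups with
commutator subgroup of order two \cite{Len,HV}, and are controlled by the
reflections of \cite{AHS}. Cyclic covers of configuration spaces branched
along resultants also underlie the multiple Dirichlet series of
\cite{DP,Saw}. These works concern homology, algebras and point counts, and
our proofs do not depend on them.

\subsection{Unirationality and Cartan matrices}
Suppose that $G$ has class at most two. The commutator of an element of $C_i$
with an element of $C_j$ depends only on $i$ and $j$. Let $e_{ij}$ be its
order, and put
\begin{equation}\label{eq:cartan}
a_{ii}=2,\qquad a_{ij}=-|C_i|\Bigl(1-\frac1{e_{ij}}\Bigr)\quad(i\ne j).
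\end{equation}
Then $A=(a_{ij})$ is a generalized Cartan matrix. We call it \emph{tame} if
each of its indecomposable blocks is of finite or affine type.

\medskip
\noindent\textbf{Theorem A.} \emph{(Theorem~\ref{thm:main})}
Let $G$ have nilpotency class at most two. If $A$ is tame, then every
component of every $\Hur_n$ is unirational. If $A$ is not tame, then some
component of some $\Hur_n$ carries a nonzero holomorphic form of positive
degree.
\medskip

The branch points of type $C_i$ determine a divisor on an abelian cover of the
line, whose genus is computed from the $i$-th row of $A$. If $(An)_i\ge0$,
linear equivalence replaces this divisor by a smaller one. This step is a
geometric form of Lagrange's descent for conics, and it plays the role of a
simple reflection. In the tame case it can always be repeated.

For the converse we use square-integrable products of linear forms, as in
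\cite{DM}. Their orders along the boundary of $\overline M_{0,N+1}$ are values
of a quadratic function. The main point is to find a minimal vector at which
this function vanishes exactly.

\subsection{Hurwitz spaces of general type}
The covers produced in the second half of Theorem~A may be ramified at
infinity, and their monodromy group may be smaller than $G$. Our second result
concerns covers of $\PP^1$ with many branch points of every type, and it
applies to groups that need not be nilpotent.

\medskip
\noindent\textbf{Theorem B.} \emph{(Theorem~\ref{thm:gt})}
Assume that every element of $G$ that commutes with some element of each $C_i$
is central. Let $\Gamma$ be a connected graph on $\II$ such that, for each
edge $ij$, no element of $C_i$ commutes with an element of $C_j$. Suppose that
$\Gamma$ is triangle-free with spectral radius greater than $2$, or that it has
spectral radius greater than $3$. Then every component of $\mathcal H_n$ is of
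general type whenever $N$ is large and $n/N$ is close to the normalized Perron
vector of $\Gamma$.

\subsection{Groups attached to graphs}
For a connected simple graph $\Gamma$ on $\II$, with $\theta\ge2$, let
\[
G_\Gamma=\langle z,g_1,\dots,g_\theta\mid z\text{ central},\ z^2=g_i^2=1,\
[g_i,g_j]=z^{T_{ij}}\rangle,
\]
where $T$ is the adjacency matrix. We take $C_i=\{g_i,zg_i\}$, so that
$A=2-T$. For triangle-free graphs the thresholds of Theorems~A and~B agree.

\medskip
\noindent\textbf{Theorem C.} \emph{(Theorems~\ref{thm:graph} and~\ref{thm:E10})}
Let $\Gamma$ be triangle-free. If $\Gamma$ is a finite or affine Dynkin
diagram, then all components of all $\mathcal H_n$ are unirational. Otherwise
infinitely many $\mathcal H_n$ are nonempty and of general type. For
$\Gamma=E_{10}$, the least $N$ for which some $\Hur_n$ has a non-unirational
component satisfies $1240\le N<2480$.

\subsection{Organization of the paper}
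Section~2 gives equations for the Hurwitz spaces of groups of class two and
collects facts on valuations. Section~3 contains the reduction step.
In Section~4 we construct holomorphic forms and complete the proof of
Theorem~A. Theorem~B is proved in Section~5. Section~6 lists the tame pairs
and treats the groups $G_\Gamma$.

\section{Preliminaries}
We fix our conventions for Hurwitz spaces, describe these spaces explicitly
in class two, and state the facts on log discrepancies needed in Section~5.

\subsection{Hurwitz spaces}
Let $\Conf_n$ be the variety of tuples $f=(f_1,\dots,f_\theta)$ of monic
polynomials with $\deg f_i=n_i$ and squarefree product. We say that the roots
of $f_i$ have \emph{color} $i$. Let $B_f$ be the set of all roots, and take a
base point $*$ far out on the positive real axis. The fiber of
$\Hur_n\to\Conf_n$ over $f$ is the set of homomorphisms
$\pi_1(\CC\setminus B_f,*)\to G$ that send a positive simple loop around a
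root of color $i$ into $C_i$. This is a finite covering, hence a finite
\'etale morphism of varieties. Nothing is required at infinity.

The union of the $\Hur_n$ with $|n|=N$ is the covering of the space of
squarefree monic polynomials of degree $N$ defined by the usual braid action
on $X^N$. On a component $Y$, the subgroup $G'$ generated by the entries of
the tuple is constant, and so is the union $X'$ of their $G'$-classes. This
gives the following.

\begin{lemma}\label{lem:sub}
Every component of $\Hur_n$ is a component of a Hurwitz space of a pair
$(G',X')$, with $X'\subseteq X$ and with $N$ branch points, in which every
class of $X'$ occurs.
\end{lemma}

Color the indices $1,\dots,N$ so that $n_i$ of them have color $i$, and let
$\Sigma=\prod_iS_{n_i}$ be the group of color-preserving permutations. For
$N\ge5$, the space $\mathcal H_n$ is, birationally, the covering of the free
locus of $M_{0,N}/\Sigma$ whose fiber consists of the tuples with product $1$
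up to simultaneous conjugation. Each component of $\mathcal H_n$ is dominated
by a component of $\Hur_n$.

\subsection{Groups of class two}
In this subsection and in Sections~3 and~4, $G$ has class at most two. Choose
$g_i\in C_i$, and put
\[
z_{ij}=g_ig_jg_i^{-1}g_j^{-1},\qquad Z_i=\langle z_{ij}\mid j\in\II\rangle .
\]
Then $z_{ij}=z_{ji}^{-1}$ is central of order $e_{ij}$, and $C_i=g_iZ_i$. By
\cite[Theorem~4.3]{Kac} and the Perron--Frobenius theorem, $A$ is tame if and
only if $\rho(2-A)\le2$.

\begin{lemma}\label{lem:tame}
Suppose that $A$ is tame.

{\upshape(1)} The Cartan matrix of each pair $(G',X')$ with $X'\subseteq X$ is
tame.

{\upshape(2)} If all $n_j>0$, then $(An)_i\ge0$ for some $i$.
\end{lemma}

\begin{proof}
(1) Consider the nonnegative $X\times X$ matrix with entries
$1-1/\ord[g,h]$. It acts on the functions that are constant on classes by the
transpose of $2-A$. Since it is $G$-invariant, it has a nonnegative Perron
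vector of this kind, so its spectral radius is $\rho(2-A)$. The matrix for
$X'$ is a principal submatrix.

(2) Otherwise $(2-A)n>2n$ in every coordinate, which forces $\rho(2-A)>2$.
\end{proof}

For $f\in\Conf_n$, let $D_i(f)\to\PP^1$ be the smooth projective model of the
quotient of the curve
\begin{equation}\label{eq:kummer}
y_j^{e_{ij}}=f_j(x)\qquad(j\ne i)
\end{equation}
by the kernel of the homomorphism $\prod_{j\ne i}\mu_{e_{ij}}\to Z_i$ that sends
$\exp(2\pi\sqrt{-1}/e_{ij})$ to $z_{ij}$. It is a $Z_i$-cover with local
monodromy $z_{ij}$ at the roots of $f_j$. It does not depend on $f_i$, and it
is connected if all $n_j>0$.

\begin{lemma}\label{lem:model}
The variety $\Hur_n$ parametrizes the tuples $f\in\Conf_n$ together with a
marked point of $D_i(f)$ over each root of $f_i$, for every $i$.
\end{lemma}

\begin{proof}
The branches $y_j\sim x^{n_j/e_{ij}}$ identify the fiber of $D_i(f)$ over $*$
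with $Z_i$, hence with $C_i$. Let $\phi$ be a point of $\Hur_n$ over $f$. We
have $g^{-1}hg=hz_{ij}$ for $h\in C_i$ and $g\in C_j$. Thus $D_i(f)$ is the
covering associated with the right action of the fundamental group on $C_i$ by
conjugation through $\phi$.

Let $\gamma$ be a path from $*$ to a root of $f_i$, and let $\ell_\gamma$ be
the simple loop that it defines. Transport $\phi(\ell_\gamma)\in C_i$ along
$\gamma$. If a loop $\beta$ is put in front of $\gamma$, then
$\phi(\ell_\gamma)$ becomes $\phi(\beta)\phi(\ell_\gamma)\phi(\beta)^{-1}$, and
transport along $\beta$ undoes this change. So the resulting point of $D_i(f)$
does not depend on $\gamma$. We obtain a map of coverings of $\Conf_n$. It is
bijective on fibers because the fundamental group is free on $N$ simple loops.
\end{proof}

\subsection{Log discrepancies}
A divisorial valuation of a function field is one of the form
$\nu=q\ord_E$, where $q>0$ is rational and $E$ is a prime divisor on a smooth
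model. For a nonzero rational $m$-canonical form $\Omega$, put
\[
a_\Omega(\nu)=q\Bigl(1+\frac{\ord_E\Omega}{m}\Bigr).
\]
If $\nu$ has a center on a smooth model $V$, let $a_V(\nu)$ be this number for
a local generator $\Omega$ of the canonical sheaf. We use the following
standard facts; see \cite[Sections~2.3 and~5.2]{KM}.

\begin{itemize}
\item[(V1)] The number $a_\Omega(\nu)$ is unchanged when $\nu$ and $\Omega$ are
extended to a finite field extension. The form $\Omega$ is holomorphic if and
only if $a_\Omega(\nu)\ge1$ for every divisorial $\nu$ with value group $\ZZ$.
\item[(V2)] If $u_1,\dots,u_r$ are part of a regular system of parameters at a
point of the center, then $a_V(\nu)\ge\sum\nu(u_k)$. If $\nu$ has value group
$\ZZ$, then $a_V(\nu)$ is an integer and is at least the codimension of the
center.
\item[(V3)] Let $x_1,\dots,x_N$ be coordinates on an affine space $V$ on which
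$\nu$ has a center. Call the classes of the relation $\nu(x_a-x_b)>0$
\emph{clusters}. If rational numbers $d_{ab}$ satisfy
$\sum_{\{a,b\}\subseteq S}d_{ab}\le|S|-1$ for all nonempty subsets $S$ of
clusters, then
\[
\sum_{a<b}d_{ab}\,\nu(x_a-x_b)\le a_V(\nu).
\]
\end{itemize}
For (V3), resolve the arrangement by blowing up its diagonals \cite{DCP}. The
divisor belonging to $S$ has log discrepancy $|S|-1$, so the pair is log
canonical near the center. The same holds if some of the $x_a$, lying in
different clusters, are constants.

\section{Reduction of the number of branch points}
This section proves the positive half of Theorem~A.

\subsection{The reduction step}

\begin{prop}\label{prop:red}
Suppose that all $n_j>0$ and that $(An)_i\ge0$. There is $n'<n$ such that every
component of $\Hur_n$ is dominated by $Y'\times\mathbb A^{|n|-|n'|}$ for some
component $Y'$ of $\Hur_{n'}$.
\end{prop}

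\begin{proof}
\textbf{Step 1.} The curve $D=D_i(f)$ is connected and has degree $d=|C_i|$
over $\PP^1$. Let $p$ be its genus and let $\infty_1,\dots,\infty_m$ be its
points at infinity. The Riemann--Hurwitz formula gives
\[
2p+d+m-2=-\sum_{j\ne i}a_{ij}n_j\le 2n_i .
\]
Since $d\ge m$, we get $n_i\ge p+m-1$. We also get $n_i>p$ if $d\ge2$, and this
is clear if $d=1$. Let $n'$ be obtained from $n$ by replacing $n_i$ with $p$.

\textbf{Step 2.} Let $Y'$ be a component of $\Hur_{n'}$ and $K=\CC(Y')$. By
Lemma~\ref{lem:model}, its generic point provides the curve $D$ over $K$ and a
divisor $\Delta'$ of degree $p$ on $D$, lying over the roots of a monic
polynomial $f_i'$. The class of $\Delta'$ is generic in $\operatorname{Pic}^pD$.
Put
\[
V=H^0\bigl(D,\Delta'+(n_i-p)\infty_1\bigr).
\]
Because the $f_j$ are monic, each $\infty_k$ is $K$-rational and has a formal
parameter $t_k$ over $K$ with $t_k^{d/m}=1/x$. For $\varphi\in V$, let
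$\ell_1(\varphi)$ be the coefficient of $t_1^{p-n_i}$, and let
$\ell_k(\varphi)=\varphi(\infty_k)$ for $k>1$. A generic line bundle of degree
$n_i-m\ge p-1$ has no $H^1$. Hence $\dim V=n_i-p+1$, and the linear forms
$\ell_1,\dots,\ell_m$ are independent.

The function $f_i=f_i'\Nm(\varphi)$ is a polynomial in $x$ of degree at most
$n_i$. Its coefficient of $x^{n_i}$ is $\pm(\ell_1\cdots\ell_m)^{d/m}$. So the
locus in $V$ where $f_i$ is monic of degree $n_i$ is a union of hypersurfaces
$\ell_1\cdots\ell_m=\zeta$ with $\zeta\in\CC^\times$. Each is rational over
$K$. Spreading out over all components $Y'$, we obtain a variety $W$ over a
dense open subset of $\Hur_{n'}$. Its components are birational to varieties
$Y'\times\mathbb A^{n_i-p}$.

\textbf{Step 3.} On the open subset of $W$ where $f_1\cdots f_\theta$ is
squarefree, we define a morphism to $\Hur_n$. The marked points of color $i$
are those of the divisor
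$\operatorname{div}\varphi+\Delta'+(n_i-p)\infty_1$. Now let $x$ be a root of
$f_j$ with $j\ne i$. Every point of $D$ over $x$ has ramification index
$e_{ij}$, so
\[
f_i(x)=f_i'(x)\,r(x)^{e_{ij}},\qquad
r(x)=\prod_{P\in D,\ P\mapsto x}\varphi(P)\ne0 .
\]
The old marked point over $x$ is the class of a solution of the equations
\eqref{eq:kummer} for $D_j$. Multiply its coordinate $y_i$ by $r(x)$ and keep
the other coordinates. This operation commutes with the action of the roots of
unity, and it gives the new marked point.

\textbf{Step 4.} Take a general point of a component $Y$ of $\Hur_n$, and let
$\Delta$ be its divisor of marked points of color $i$. The $f_j$ with $j\ne i$
are general, and $\Delta$ is general on $D$. Hence
$\Delta-(n_i-p)\infty_1$ is linearly equivalent to a unique effective divisor
$\Delta'$, which is general in $\operatorname{Sym}^pD$. Choose $\varphi$ with
divisor $\Delta-\Delta'-(n_i-p)\infty_1$, and scale it so that
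$f_i'\Nm(\varphi)$ is monic. Dividing by the numbers $r(x)$ gives a point of
$\Hur_{n'}$ over a general point of $\Conf_{n'}$. Together with $\varphi$, it
is a point of $W$ mapping to the given point. Therefore one of the finitely
many components of $W$ dominates $Y$.
\end{proof}

\subsection{The tame case}

\begin{thm}\label{thm:uni}
If $A$ is tame, then every component of every $\Hur_n$ is unirational.
\end{thm}

\begin{proof}
We use induction on $N$, for all tame pairs at once. For $N=0$ the space is a
point. For $N>0$, Lemma~\ref{lem:sub} and Lemma~\ref{lem:tame}(1) allow us to
assume that all $n_j>0$. Then Proposition~\ref{prop:red} applies, by
Lemma~\ref{lem:tame}(2).
\end{proof}

\section{Holomorphic forms}
We first reduce the construction of a holomorphic form to a numerical
condition. We then verify this condition whenever $A$ is not tame.

\subsection{Critical vectors}
A \emph{label} of color $i$ is a pair $(i,\chi)$ with
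$\chi\in\operatorname{Hom}(Z_i,\QQ/\ZZ)$. Let $U$ be the set of labels. For
$u=(i,\chi)$ and $v=(j,\psi)$, put
\[
c_{uv}=\langle\chi(z_{ij})+\psi(z_{ji})\rangle .
\]
The matrix $(c_{uv})$ is symmetric, and $c_{uv}=0$ if $u$ and $v$ have the same
color. Let $M=1-(c_{uv})$. For $k\in\NN^U$, define
\begin{equation}\label{eq:w}
w(k)=\tfrac12\bigl(k^{\mathsf T}Mk+|k|\bigr)-1
=|k|-1+\sum_u\binom{k_u}2-\sum_{\{u,v\}}c_{uv}k_uk_v .
\end{equation}
We identify a label with the corresponding unit vector. Note that $w(k)=0$ if
$|k|=1$, and $w(k)>0$ if $|k|=2$.

\begin{definition}
A vector $k\in\NN^U$ is \emph{critical} if $|k|\ge3$, $w(k)=0$, and $w(l)>0$
for all $l<k$ with $|l|\ge2$.
\end{definition}

\begin{prop}\label{prop:form}
Let $k$ be critical, and let $n_i$ be the sum of the $k_u$ over the labels of
color $i$. Then some component of $\Hur_n$ carries a nonzero holomorphic
$(N-2)$-form.
\end{prop}

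\begin{proof}
Let $\widetilde Y\to\Hur_n$ be the $\Sigma$-covering that numbers the roots
$x_1,\dots,x_N$, and let $P_a$ be the marked point over $x_a$. Give each index
$a$ a label $u_a=(i_a,\chi_a)$ of its color, using each label $u$ exactly $k_u$
times.

For a label $(i,\chi)$, the monomial
$y_\chi=\prod_jy_j^{e_{ij}\langle\chi(z_{ij})\rangle}$ in the coordinates
\eqref{eq:kummer} is a function on $D_i(f)$. The unit
$\prod_ay_{\chi_a}(P_a)^{-1}$ on $\widetilde Y$ is locally a product of powers
of the $x_a-x_b$, with exponents congruent to $-c_{u_au_b}$ modulo $\ZZ$.
Multiply it by the Vandermonde determinant of the roots with label $u$, for
each $u$. For each pair of distinct labels, multiply it also by a suitable
integral power of the resultant of the two sets of roots. We get a unit $h$
which, up to a root of unity, is locally a branch of
\[
\prod_{a<b}(x_a-x_b)^{M_{u_au_b}} .
\]
Let $\eta$ be the contraction of $h\,dx_1\wedge\dots\wedge dx_N$ with the
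vector fields $\sum\partial/\partial x_a$ and $\sum x_a\,\partial/\partial x_a$.

The degree of $h$ is $w(k)-N+1=1-N$. Thus $\eta$ is locally the pullback of a
top form on $M_{0,N+1}$, the quotient of the configuration space by affine
transformations. Some power of this multivalued form is single-valued. Hence
$\eta$ is the pullback of a top form $\eta'$ on a finite \'etale covering of
$M_{0,N+1}$.

The boundary of $\overline M_{0,N+1}$ has normal crossings. Its components
correspond to the subsets $S\subsetneq\{1,\dots,N\}$ with $|S|\ge2$. Near such a
component, the differences of the $x_a$ with $a\in S$ are divisible by a local
equation $\varepsilon$. The volume form then contributes
$\varepsilon^{|S|-2}d\varepsilon$. If $l$ counts the labels in $S$, the order of
the multivalued form is therefore
\[
\sum_{\{a,b\}\subseteq S}M_{u_au_b}+|S|-2=w(l)-1>-1 .
\]
So $\eta'$ is square-integrable. A square-integrable top form is holomorphic,
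and hence so is its pullback $\eta$.

The sum $\sum_{\sigma\in\Sigma}\sigma^*\eta$ descends to a holomorphic form on
$\Hur_n$. It remains to show that it is not zero. The group $\prod_aZ_{i_a}$
acts on $\widetilde Y$ by moving the marked points, and $\eta$ is an eigenvector
with character $(-\chi_a)_a$. If $\sigma$ does not preserve the labels, then
$\sigma^*\eta$ has a different character. If $\sigma$ preserves the labels, then
$\sigma^*\eta=\eta$, because the sign of the Vandermonde determinants cancels
that of the volume form. The sum is thus nonzero on at least one component.
\end{proof}

\subsection{Existence of critical vectors}

\begin{lemma}\label{lem:half}
Suppose that $|k|\ge2$, that $w(k)\le0$, and that $c_{uv}\in\{0,\frac12\}$ on the
support of $k$. Then there is a critical vector $l\le k$.
\end{lemma}

\begin{proof}
Choose $l\le k$ minimal with $|l|\ge2$ and $w(l)\le0$. Then $|l|\ge3$, and $w$
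takes values in $\frac12\ZZ$ below $k$. Suppose that $w(l)=-s\le-\frac12$. For
$u$ in the support of $l$ we have $w(l-u)\ge\frac12$, so
\[
(Ml)_u=w(l)-w(l-u)\le-s-\tfrac12 .
\]
It follows that
\[
1-s=w(l)+1=\tfrac12\sum_ul_u\bigl((Ml)_u+1\bigr)
\le\tfrac{|l|}2\bigl(\tfrac12-s\bigr)\le\tfrac12-s ,
\]
which is absurd. Hence $w(l)=0$.
\end{proof}

In the remaining cases we find a vector $k$ such that
\begin{equation}\label{eq:weak}
|k|\ge2,\qquad w(k)=0,\qquad w(l)\ge0\ \text{ for all }0<l\le k .
\end{equation}
Then a minimal $l\le k$ with $|l|\ge2$ and $w(l)=0$ is critical.

\begin{lemma}\label{lem:hyp}
Let $U'\subseteq U$, and let $M'$ be the corresponding principal submatrix of
$M$. Suppose that $k^*\in\NN^{U'}$ satisfies $(M'k^*)_u=-1$ for all $u\in U'$,
and that $s^*=|k^*|\ge9$. A critical vector exists if one of the following
holds.

{\upshape(1)} $w(l)\ge0$ for all $l\le k^*$ with $3\le|l|\le s^*/2$.

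{\upshape(2)} $M'$ has exactly one negative eigenvalue.
\end{lemma}

\begin{proof}
Expanding \eqref{eq:w} gives $w(k^*-l)=w(l)$. Under (1), the vector $k=k^*-u$
therefore satisfies \eqref{eq:weak} for any $u$ in the support of $k^*$.

Assume (2). Since $(k^*)^{\mathsf T}M'k^*=-s^*<0$, the form $M'$ is positive
semidefinite on the orthogonal complement of $k^*$. Hence
$l^{\mathsf T}M'l\ge-|l|^2/s^*$. For $3\le|l|\le s^*/2$ we obtain
\[
w(l)\ge\frac{|l|(s^*-|l|)}{2s^*}-1\ge\frac{s^*-9}{2s^*}\ge0 .\qedhere
\]
\end{proof}

Let $B_e$ be the circulant matrix $(\langle(a-b)/e\rangle)_{a,b\in\ZZ/e}$. It
multiplies constant vectors by $(e-1)/2$. Its other singular values are
$1/|1-\zeta|$, where $\zeta^e=1$ and $\zeta\ne1$.

\begin{prop}\label{prop:crit}
If $A$ is not tame, then a critical vector exists.
\end{prop}

\begin{proof}
We use only labels whose colors belong to one indecomposable block of $A$ of
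indefinite type.

\textbf{Case 1: all $e_{ij}\le2$.} Here $c_{uv}\in\{0,\frac12\}$. For $u$ of
color $i$, the sum of $c_{uv}$ over the labels $v$ of color $j\ne i$ is
$-a_{ji}/2$. Thus the spectral radius of $(c_{uv})$ exceeds $1$, and there is
$k\in\NN^U$ with $k^{\mathsf T}Mk<0$. Lemma~\ref{lem:half} applies to a large
multiple of $k$.

\textbf{Case 2: some $e=e_{ij}\ge4$.} For each of the $e$ possible values on
$z_{ij}$, choose one character of $Z_i$ and one character of $Z_j$. The block of
$(c_{uv})$ between these two sets of labels is $B_e$.

If $e=4$ or $e=5$, then $|1-\zeta|>1$ for all $\zeta\ne1$ with $\zeta^e=1$. So
$M'$ has exactly one negative eigenvalue. Apply Lemma~\ref{lem:hyp}(2) with all
entries of $k^*$ equal to $2$ if $e=4$, and equal to $1$ if $e=5$.

If $e\ge6$, put $t=\lfloor e/2\rfloor$ and $t'=e+1-t$. Then $3\le t<t'\le e-2$
and $2t'\le e+3$. Up to the order of the columns, $eB_e$ contains the submatrix
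\[
\begin{pmatrix}
e-2&t-1&t'-1\\
e-1&t&t'\\
0&t+1&t'+1
\end{pmatrix}.
\]
Let $k$ be the sum of the six corresponding labels. The entries add up to $5e$,
so $w(k)=0$. For \eqref{eq:weak}, we need each $r\times s$ submatrix to have sum
at most $(r+s-1)e$. This is clear if $r=1$ or $s=1$. It holds in sizes
$2\times3$ and $3\times2$ because every row and every column has sum at least
$e$. Finally, a $2\times2$ submatrix has sum at most
\[
\max\{2e+2t'-4,\ e+2t',\ 2e+4\}\le3e .
\]

\textbf{Case 3: all $e_{ij}\le3$, and $e_{12}=3$ after renumbering.} If the block
had rank two, it would be the affine matrix with $a_{12}=a_{21}=-2$. So we may
assume that $e_{23}>1$. We choose three sets of three labels, each set having a
single color.

If $e_{23}=2$, then $Z_2$ has at least two characters with any given value on
$z_{12}$. Take one set of color $1$ and two disjoint sets of color $2$, each
realizing all three values on $z_{12}$. If $e_{23}=3$, choose a character
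$\lambda$ of order three of $[G,G]$ that is nontrivial on both $z_{12}$ and
$z_{23}$, after first replacing $[G,G]$ by its subgroup generated by the
$z_{ij}$ of our block. This is possible because that subgroup has exponent
dividing six. Take the labels $(i,a\lambda|_{Z_i})$ with $i=1,2,3$ and
$a\in\ZZ/3$.

In both situations, the block of $(c_{uv})$ between two of the three sets is
zero, $B_3$ or $B_3^{\mathsf T}$. The nonzero blocks form a path or a triangle.

For a path, $(c_{uv})$ has eigenvalues $\sqrt2,0,-\sqrt2$ on the vectors that are
constant on each set. On their orthogonal complement its norm is at most
$\sqrt{2/3}$. Apply Lemma~\ref{lem:hyp}(2), with $k^*$ equal to $3$ on the middle
set and to $2$ on the other two.

For a triangle, let $k^*$ be the sum of the nine labels. We check
Lemma~\ref{lem:hyp}(1). If $|l|=3$, the last sum in \eqref{eq:w} is at most
$3\cdot\frac23=2$. If $|l|=4$, two of the labels lie in the same set. Each of the
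other two contributes at most $1$ with this pair, so the sum is at most
$2+\frac23<3$. Thus $w(l)\ge0$.
\end{proof}

\subsection{The classification}

\begin{thm}\label{thm:main}
Let $G$ have nilpotency class at most two. The following are equivalent.

{\upshape(1)} The matrix $A$ of \eqref{eq:cartan} is tame.

{\upshape(2)} Every component of every $\Hur_n$ is unirational.

{\upshape(3)} No component of any $\Hur_n$ carries a nonzero holomorphic form of
positive degree.
\end{thm}

\begin{proof}
Theorem~\ref{thm:uni} shows that (1) implies (2), and (2) clearly implies (3).
If (1) fails, then so does (3), by Propositions~\ref{prop:crit}
and~\ref{prop:form}.
\end{proof}

\section{Hurwitz spaces of general type}
Now $G$ is any finite group. We write down pluricanonical forms on
$M_{0,N}/\Sigma$ with very few poles, and show that the ramification of
$\mathcal H_n$ removes them.

Let $\Gamma$ be a connected graph on $\II$ with adjacency matrix $T$. Put
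$\rho=\rho(T)$, and let $\xi$ be the positive eigenvector of $T$ with
$\sum\xi_i=1$.

\begin{thm}\label{thm:gt}
Assume the following.

{\upshape(1)} If $ij$ is an edge, no element of $C_i$ commutes with an element of
$C_j$.

{\upshape(2)} An element of $G$ that commutes with some element of each $C_i$ is
central.

{\upshape(3)} Either $\Gamma$ is triangle-free and $\rho>2$, or $\rho>3$.

\noindent Then there are $\epsilon>0$ and $N_0$ such that every component of
$\mathcal H_n$ is of general type whenever $N\ge N_0$ and
$|n_i/N-\xi_i|<\epsilon$ for all $i$.
\end{thm}

Throughout the proof, $\epsilon$ is small and $N_0$ is large.

\subsection{Choice of exponents}
Put $\delta=1/200$. By (3), there is a rational number $c$ with
$1<c\rho<1+\delta$ such that either $\Gamma$ is triangle-free and $c\le\frac12$,
or $c\le\frac13$. Define $b_i\in\QQ$ by
\begin{equation}\label{eq:b}
b_i(n_i-1)-c\,(Tn)_i=-2-\delta .
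\end{equation}
The $b_i$ are close to $c\rho$, so $1<b_i<1+\delta$. For distinct indices $a,a'$
of colors $i,j$, put
\[
\mu_{aa'}=\begin{cases}b_i,&i=j,\\-c\,T_{ij},&i\ne j.\end{cases}
\]
For a set $S$ of indices, let $\mu(S)$ be the sum of $\mu_{aa'}$ over the pairs in
$S$. Let $E(S)$ be the number of pairs in $S$ with adjacent colors, and $I(S)$ the
number of pairs with equal colors.

\begin{lemma}\label{lem:num}
Let $s=|S|$ with $2\le s\le N/2$.

{\upshape(1)} $-\mu(S)\le\frac45(s-1)$, and $-\mu(S)\le\frac23(s-1)$ if $s\le22$.

{\upshape(2)} If $s\le6$, then $cE(S)\le\lambda_s\,(s-1+I(S))$, where
$\lambda_s=1-1/\max\{2,s-1\}$.
\end{lemma}

\begin{proof}
The symmetric matrix $Q=\operatorname{diag}(b_i)-cT$ is close to $c(\rho-T)$,
which is positive semidefinite with one-dimensional kernel. So $Q$ has at most one
negative eigenvalue. By \eqref{eq:b}, $-1-\delta<(Qn)_i<-1$. Thus $Q$ is positive
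semidefinite on the orthogonal complement of $n$. If $k$ counts the colors in $S$,
it follows that
\[
k^{\mathsf T}Qk\ge\frac{(k^{\mathsf T}Qn)^2}{n^{\mathsf T}Qn}
\ge-\frac{(1+\delta)^2s^2}N .
\]
Since $2\mu(S)=k^{\mathsf T}Qk-\sum b_ik_i$, we get
\begin{equation}\label{eq:mu}
-\mu(S)\le0.51\,s\,(1+s/N).
\end{equation}
In the triangle-free case Mantel's theorem gives $E(S)\le s^2/4$. In either case,
$cE(S)$ is at most $\frac12,1,2$ for $s=2,3,4$ respectively. This proves (1) and
(2) for $s\le4$.

For $5\le s\le22$, \eqref{eq:mu} gives $-\mu(S)\le0.52s\le\frac23(s-1)$. For
$23\le s\le N/2$, it gives $-\mu(S)\le0.765s\le\frac45(s-1)$. This proves (1).

Let $s=5$ or $6$. If $I(S)=0$, then $cE(S)=-\mu(S)$, and (2) follows from (1). If
$I(S)\ge1$, then $cE(S)\le3$ for $s=5$ and $cE(S)\le\frac{14}3$ for $s=6$. The
right side of (2) is then at least $\frac{15}4$ and $\frac{24}5$ respectively.
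\end{proof}

Let $L=\CC(M_{0,N})$ and $K=L^\Sigma$. Fix a sufficiently divisible even integer
$m$. Let $R$ be a nonzero section of $\mathcal O(m\delta,\dots,m\delta)$ on
$(\PP^1)^N$ that is invariant under $\operatorname{SL}_2\times\Sigma$. By
\eqref{eq:b},
\[
\Omega_R=R\cdot\prod_{a<a'}(x_a-x_{a'})^{m\mu_{aa'}}
\Bigl(\frac{dx_1\wedge\dots\wedge dx_N}{\operatorname{vol}\PGL_2}\Bigr)^{\otimes m}
\]
is a $\Sigma$-invariant $m$-canonical form on $M_{0,N}$. Here division by
$\operatorname{vol}\PGL_2$ means contraction with a fixed basis of
$\mathfrak{sl}_2$. The sections $R$ embed the projective quotient of $(\PP^1)^N$
by $\operatorname{SL}_2\times\Sigma$, so the ratios of the forms $\Omega_R$
generate $K$.

\subsection{The poles}
For an edge $ij$, let $\nu_{ij}$ be the valuation of $K$, with value group $\ZZ$,
given by the divisor where a point of color $i$ meets a point of color $j$.
Step~2 below is an estimate of Reid--Tai type; compare \cite{HM}.

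\begin{prop}\label{prop:poles}
Let $\nu$ be a divisorial valuation of $K$ with value group $\ZZ$, and let
$\Omega=\Omega_R$. Then $a_\Omega(\nu)\ge1$, unless $\nu=\nu_{ij}$ for an edge
$ij$. In that case $a_\Omega(\nu)\ge\frac12$.
\end{prop}

\begin{proof}
Extend $\nu$ to $L$. Its inertia group is generated by an element
$\sigma\in\Sigma$ of some order $e$, and $\nu(L^\times)=\frac1e\ZZ$. There is a
primitive $e$-th root of unity $\zeta$ such that $\sigma(u)/u$ has residue
$\zeta^{e\nu(u)}$ for all $u\in L^\times$.

\textbf{Step 1.} Consider the stable curve at a general point of the center of
$\nu$ on $\overline M_{0,N}$. Choose a component from which every branch carries
at most $N/2$ markings. There are one or two such components. If there are two,
each has a branch with exactly $N/2$ markings. Contract the curve onto the chosen
component, and fix three markings on different branches at general constant values.
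The other markings are coordinates on a model $V=\mathbb A^{N-3}$ of $L$. The
valuation $\nu$ has a center on $V$, and its clusters have at most $N/2$ elements.

Put $B=a_V(\nu)$. Since $R$ is a polynomial on $V$,
\begin{equation}\label{eq:aB}
a_\Omega(\nu)\ge B+\sum_{a<a'}\mu_{aa'}\,\nu(x_a-x_{a'}).
\end{equation}
By Lemma~\ref{lem:num}(1) and (V3), the right side is at least $B/5$. We may
therefore assume that $B<5$.

\textbf{Step 2.} Let $\tau=\sigma^j$, with $j\in\{1,2\}$, preserve the chosen
component. We claim that $\tau$ moves fewer than $52$ indices.

The group $\PGL_2$ acts freely on the configurations with at least three distinct
points, and $V$ is a chart of the quotient. The configuration at a general point of
the center is fixed by $\tau$ composed with a M\"obius transformation. This
composite acts on the cotangent space of $(\PP^1)^N$ by a monomial matrix. A cycle
of $\tau$ of length $r$ contributes a coset of the $r$-th roots of unity to the
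eigenvalues. Passing to $V$ removes three eigenvalues.

Choose a regular system of parameters $u$ on $V$ consisting of eigenvectors of
$\tau$. The eigenvalue on $u$ determines $j\nu(u)$ modulo $\ZZ$. For a coset of the
$r$-th roots of unity these classes form a coset of $\frac1r\ZZ/\ZZ$, whose
representatives in $[0,1)$ have sum at least $(r-1)/2$. If $\tau$ moves $q$
indices, (V2) gives
\[
10>jB\ge\frac q4-3 .
\]
This proves the claim.

The claim applies to $\sigma^2$, so $e\le2\cdot52!$. By (V2),
$\sum_S(|S|-1)\le eB<5e$, where $S$ runs over the clusters. Thus at most $10e$
indices lie in clusters with more than one element. As $N$ is large, no cluster has
$N/2$ elements. The chosen component is therefore unique, and the claim applies to
$\sigma$ itself.

We may now take the three fixed markings to be singleton clusters fixed by
$\sigma$. This does not change $V$ near the center. Then $\sigma$ permutes the
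coordinates of $V$. It preserves each cluster, since it acts trivially on the
residue field.

\textbf{Step 3.} Let $s$ be the size of a largest cluster. The differences of its
coordinates span a real representation of $\langle\sigma\rangle$ of dimension
$s-1$, on which $\nu$ is positive. An eigenvector with eigenvalue $\pm1$ has
valuation at least $\frac12$. Two eigenvectors with inverse eigenvalues have
valuations with sum at least $1$. Hence $B\ge(s-1)/2$ by (V2), and so $s\le10$.

By Lemma~\ref{lem:num}(1) and (V3), the right side of \eqref{eq:aB} is now at least
$B/3$. This is at least $1$ if $s\ge7$.

\textbf{Step 4.} Suppose that $s\le6$. Let $\Sigma'\subseteq\Sigma$ be the subgroup
fixing the three chosen indices. The quotient $V'=V/\Sigma'$ is an affine space.
Since $\sigma\in\Sigma'$, the valuation $\nu$ has value group $\ZZ$ on $\CC(V')$.
The Jacobian of $V\to V'$ is a product of Vandermonde determinants, so
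\[
B'=a_{V'}(\nu)=B+\sum_{\text{equal colors}}\nu(x_a-x_{a'}).
\]
By (V2), $B'$ is a positive integer with $B'\ge s-1$. If $s=1$, then
\eqref{eq:aB} gives $a_\Omega(\nu)\ge B'\ge1$.

Let $s\ge2$. Apply (V3) with $d_{aa'}=c/\lambda_s$ for adjacent colors,
$d_{aa'}=-1$ for equal colors, and $d_{aa'}=0$ otherwise. This is allowed by
Lemma~\ref{lem:num}(2), because $\lambda_s$ is nondecreasing in $s$. Using $b_i>1$,
we obtain
\[
a_\Omega(\nu)\ge B'-c\sum_{\text{adjacent colors}}\nu(x_a-x_{a'})
\ge(1-\lambda_s)B'=\frac{B'}{\max\{2,s-1\}} .
\]
This is at least $1$ unless $B'=1$. In that case $\nu$ is given by a divisor of
$V'$, on which exactly two markings meet. If their colors are not adjacent, the
middle expression equals $1$. If they are adjacent, then $\nu=\nu_{ij}$ and
$a_\Omega(\nu)\ge\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gt}]
Let $H$ be a component of $\mathcal H_n$. Its function field is a finite extension
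of $K$. We claim that every extension of $\nu_{ij}$ to $\CC(H)$ is ramified.

The local monodromy around this divisor acts on a tuple $(g,h,g_3,\dots,g_N)$, with
$g\in C_i$ and $h\in C_j$, by conjugating $g$ and $h$ by $gh$. Suppose that the
result is the conjugate of the whole tuple by some $u\in G$. Then $u$ commutes with
$g_3,\dots,g_N$. These include an element of every class, so $u$ is central by (2).
Thus $gh$ commutes with $g$, contrary to (1). The local monodromy therefore has no
fixed point, which proves the claim.

A divisorial valuation of $\CC(H)$ with value group $\ZZ$ restricts to $d\nu$ on
$K$, where $\nu$ has value group $\ZZ$ and $d$ is the ramification index. Its log
discrepancy for $\Omega_R$ is $d\,a_{\Omega_R}(\nu)$. This is at least $1$, by
Proposition~\ref{prop:poles} and the claim. By (V1), all the forms $\Omega_R$ are
holomorphic on $H$. Their ratios generate $K$, so the $m$-canonical map of $H$ is
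generically finite.
\end{proof}

\section{Applications}

\subsection{The tame pairs}
The condition in Theorem~\ref{thm:main} can be checked block by block from the
following list.

\begin{prop}
Let $G$ have class two, and let $A$ be indecomposable with $\theta\ge2$. Then $A$
is tame exactly in the following cases.

{\upshape(1)} All nontrivial $z_{ij}$ are equal to one involution, and the graph of
noncommuting classes is a simply laced finite or affine Dynkin diagram.

{\upshape(2)} $\theta=2$ and $e_{12}=3$.

{\upshape(3)} $\theta=3$ and, after renumbering, $z_{12}$ and $z_{23}$ are distinct
involutions and $z_{13}=1$.
\end{prop}

\begin{proof}
These matrices are tame. Conversely, let $A$ be tame. Its proper principal
submatrices are of finite type. Since $a_{ij}a_{ji}\ge(e_{ij}-1)^2$, an order
$e_{ij}\ge3$ forces (2).

Suppose that all $e_{ij}\le2$. If some $Z_j$ has order at least four, we may assume
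that $z_{12}$ and $z_{23}$ are distinct involutions. The principal submatrix on
$\{1,2,3\}$ is then entrywise at most the affine matrix
\[
\begin{pmatrix}2&-1&0\\-2&2&-2\\0&-1&2\end{pmatrix}.
\]
So $A$ equals this matrix, and (3) holds. If all $Z_j$ have order two, they coincide
by connectedness, and (1) holds.
\end{proof}

\subsection{The groups $G_\Gamma$}
For $G_\Gamma$, any choice of one element from each class generates the group. So
all covers are connected as soon as all $n_i>0$. In that case $\mathcal H_n$ is
nonempty exactly when all $n_i$ are even.

\begin{thm}\label{thm:graph}
Let $\Gamma$ be connected and triangle-free, and let $G=G_\Gamma$.

{\upshape(1)} If $\Gamma$ is a finite or affine Dynkin diagram, then every component
of every $\mathcal H_n$ is unirational.

{\upshape(2)} Otherwise there is a nonempty open cone in $\mathbb R_{>0}^\theta$ such
that, for every large vector $n$ in it with even entries, $\mathcal H_n$ is nonempty
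and all its components are of general type.
\end{thm}

\begin{proof}
Since $A=2-T$, part (1) follows from Theorem~\ref{thm:uni}. In part (2) we have
$\rho(T)>2$. The first hypothesis of Theorem~\ref{thm:gt} holds by definition. The
second holds because any choice of representatives of the classes generates
$G_\Gamma$.
\end{proof}

\begin{thm}\label{thm:E10}
Let $\Gamma=E_{10}$ and $G=G_\Gamma$. Every component of $\Hur_n$ is unirational if
$N<1240$. For some $n$ with $N<2480$, a component of $\Hur_n$ is not unirational.
\end{thm}

\begin{proof}
The graph is a chain of nine vertices with a tenth vertex attached to the seventh.
The vector
\[
r=(30,61,93,126,160,195,231,153,76,115)
\]
satisfies $(Ar)_i=-1$ for all $i$, and $|r|=1240$.

Let $N<1240$; we use induction on $N$. Every proper induced subgraph of $\Gamma$ has
spectral radius at most $2$. So if some $n_i=0$, the assertion follows from
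Lemma~\ref{lem:sub}, Lemma~\ref{lem:tame}(1) and Theorem~\ref{thm:uni}. Suppose that
all $n_i>0$. If $(An)_i\le-1$ for all $i$, then $N=-r^{\mathsf T}An\ge1240$. Hence
some $(An)_i\ge0$, and Proposition~\ref{prop:red} applies.

For the second assertion, split the vertices into the two sides of the bipartite
graph $\Gamma$. Use the trivial character of $\langle z\rangle$ on one side and the
nontrivial character on the other. On these ten labels $M=A/2$, so $w(2r)=-1$. By
Lemma~\ref{lem:half} there is a critical vector $l<2r$. Now apply
Proposition~\ref{prop:form}.
\end{proof}

\subsection{Nonsolvable groups}

\begin{exm}\upshape
(1) Let $G=\operatorname{PSL}_2(7)$ with its five nontrivial classes. An element of
order seven generates its own centralizer. Join the two classes of order seven to the
other three. The resulting graph $K_{2,3}$ is triangle-free and has spectral radius
$\sqrt6$, so Theorem~\ref{thm:gt} applies.

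(2) Let $G=S_p$, where $p\ge5$ is prime. Take the class of $p$-cycles, the class of
transpositions, and any four other nontrivial classes. A $p$-cycle generates its own
centralizer, so Theorem~\ref{thm:gt} applies to the star $K_{1,5}$ centered at the
class of $p$-cycles.
\end{exm}

\end{document}
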